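\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{sectsty}
\allsectionsfont{\centering}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\renewcommand{\labelenumi}{\upshape(\roman{enumi})}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
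\newcommand{\bO}{\mathbf{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ty}[1]{\mathsf{#1}}
\newcommand{\eps}{\epsilon}

\title{\bf Alperin's weights and Brauer's bound for $3$-blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a $p$-block of a finite group with defect group $D$. Brauer conjectured in 1946 that $B$ has at most $|D|$ irreducible complex characters. We prove this for $p=3$, using the classification of finite simple groups and the numerical blockwise Alperin weight conjecture, a proof of which was recently announced. Two steps of the argument apply to every prime. We bound the class number of a group with a self-centralising normal $p$-subgroup by means of a generalised character built from Gauss sums, and we reduce Brauer's conjecture to an inequality for blocks of quasi-simple groups and their $p'$-extensions.
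\end{abstract}

\section{Introduction}

Let $G$ be a finite group, $p$ a prime and $B$ a $p$-block of $G$ with defect group $D$. Write $k(B)=|\Irr(B)|$ and $l(B)=|\IBr(B)|$. Alperin's weight conjecture \cite{Alp87} computes $l(B)$ from $p$-local data. One consequence is that $l(B)$ is at least the corresponding number for the Brauer correspondent of $B$. This lower bound was studied by Malle, Navarro and Tiep \cite{MNT}. Feng, Mart\'inez and Rossi \cite{FMR} reduced its blockwise form to simple groups, proved it for $2$-blocks of maximal defect, and used it to detect normal Sylow subgroups. Feng \cite{Fen26} obtained the block-free bound for $p>5$, and a proof of the numerical blockwise weight conjecture itself has now been announced in \cite{OAI}.

Counting weights gives no evident bound from above, because nothing in the conjecture limits their number. The expected upper bound is much older \cite{Bra46}.

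\begin{conj}[Brauer]\label{conj}
If $B$ is a $p$-block of a finite group with defect group $D$, then $k(B)\le |D|$.
\end{conj}

Brauer and Feit \cite{BF} proved that $k(B)\le |D|^2/4+1$. For $p$-solvable groups, Nagao \cite{Nag} reduced Conjecture \ref{conj} to the $k(GV)$-problem, whose solution was completed in \cite{GMRS}. The conjecture is also known for many small defect groups (see \cite{Sam14}), and for $3$-blocks of defect at most $4$ \cite{AS}. Malle \cite{Mal18} showed that a block of a quasi-simple group is not a minimal counterexample if $p\ge5$, or if it is a principal $3$-block. Our main result settles the prime $3$.

\begin{theoA}\label{thmA}
Brauer's Conjecture \ref{conj} holds for all $3$-blocks of all finite groups.
\end{theoA}

The proof uses the main theorem of the preprint \cite{OAI}, recalled as Theorem \ref{thm:awc}, for the prime $3$. It also uses the classification of finite simple groups. All other quoted results are published.

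The first step needs neither of these two inputs. We denote by $k(G)$ the number of conjugacy classes of $G$, and by $B_0(G)$ its principal block.

\begin{theoA}\label{thmB}
Let $p$ be any prime and let $G$ be a finite group in which $V=\bO_p(G)$ contains its centraliser. Then
\[k(G)\le |V|\cdot k\bigl(B_0(G/V)\bigr).\]
\end{theoA}

When $G/V$ is a $p'$-group this is the inequality of the $k(GV)$-problem. In general it bounds $k(G)$ in terms of a block of smaller defect, as an induction requires. The proof is based on Kn\"orr's generalised character $\delta(h)=|V:\C_V(h)|$ \cite{Kno}. Gow \cite{Gow} and Robinson and Thompson \cite{RT} exploited a square root of $\delta$ that exists for self-dual modules. We construct, for an arbitrary module, a function $\theta$ with $|\theta|^2=\delta$ on $p$-regular elements, at the price of allowing cyclotomic integers as coefficients. Its values are the products of Gauss sums that occur in Kondo's work \cite{Kon}, with conjugacy classes and characters exchanged.

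The second step is a reduction theorem. Let $b$ be a block, with defect group $D_b$ and fusion system $\cF_b$, of a quasi-simple group $L$ whose centre has order prime to $p$. We identify blocks of such covers of the same simple group when they have the same characters. Set
\[\gamma(b)=\sup\ k(\tilde b)/|D_b|,\]
where $\tilde b$ runs over the blocks covering $b$ of all finite groups that contain $L$ as a normal subgroup of $p'$-index.

\begin{theoA}\label{thmC}
Let $p$ be any prime, and suppose that $B$ is a counterexample to Conjecture \ref{conj} with $|D|$ as small as possible. Then some block $b$ as above satisfies $1<|D_b|\le|D|$, $\bO_p(\cF_b)=1$ and $\gamma(b)>5^{-1/3}$.
\end{theoA}

Finally, for $p=3$ we show that such a block would have $\gamma(b)\le 0.54<5^{-1/3}$. We carry out this last step for the prime $3$ only. The tightest cases have a defect group with an abelian maximal subgroup, and we treat them all at once by a local argument. It combines Robinson's form of the weight conjecture \cite{Rob04} with an analysis of radical subgroups modelled on that of Oliver \cite{Oli}.

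The sections are arranged as follows. Theorem \ref{thmB} is proved in Section \ref{sec:gauss}. Section \ref{sec:weights} draws the consequences of the weight conjecture that lead, in Section \ref{sec:red}, to Theorem \ref{thmC}. Section \ref{sec:abelian} contains the local argument. Quasi-simple groups are treated in Section \ref{sec:qs}, and Theorem \ref{thmA} is deduced in Section \ref{sec:end}.

\section{Gauss sums and proof of Theorem \ref{thmB}}\label{sec:gauss}

Our notation for characters and blocks follows \cite{Nav98}. For a finite group $H$, let $H^0$ be its set of $p$-regular elements and $z(H)$ its number of irreducible characters of defect zero. For a finite $H$-set $\Omega$, put
\[k(H,\Omega)=\sum_{\omega\in\Omega/H}k(H_\omega)=\sum_{\omega\in\Omega}\frac{k(H_\omega)}{|H:H_\omega|}.\]
We use the following facts from \cite{Gal,Nag} without comment. If $N\unlhd G$ and $\Omega\subseteq\Irr(N)$ is $G$-stable, then at most $k(G/N,\Omega)$ irreducible characters of $G$ lie over $\Omega$. Equality holds if $N$ is abelian and complemented. We have $k(M)\le|H:M|k(H)$ for $M\le H$. Hence $k(H,\Omega)\le m\,k(H,\Omega')$ whenever there is an $H$-map $\Omega\to\Omega'$ with fibres of size at most $m$. In particular $k(G)\le k(N)k(G/N)$.

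Let $\zeta=e^{2\pi i/p}$. For a finite $\FF_p$-space $V$ and $g\in\GL(V)$, put $\delta(g)=|V:\C_V(g_{p'})|$.

\begin{pro}\label{pro:theta}
There is a $\mathbb Z[\zeta]$-linear combination $\theta$ of the irreducible characters of $\GL(V)$ with the following properties.
\begin{enumerate}
\item We have $\theta(1)=1$. If $g\neq1$ is $p$-regular, then $\theta(g)$ is divisible by $1-\zeta$ in the ring of algebraic integers.
\item We have $|\theta(g)^\sigma|^2=\delta(g)$ for every $g$ and every Galois automorphism $\sigma$.
\end{enumerate}
\end{pro}

\begin{proof}
Choose generators $\omega_d$ of the groups $\FF_{p^d}^\times$ that are compatible with the norm maps. Define a perfect pairing on $\FF_{p^d}^\times$ by
\[\langle\omega_d^a,\omega_d^b\rangle_d=e^{2\pi i ab/(p^d-1)}.\]
Then $\langle\lambda,x\rangle_{dm}=\langle\lambda,\mathrm N(x)\rangle_d$ for $\lambda\in\FF_{p^d}^\times$ and $x\in\FF_{p^{dm}}^\times$. Put
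\[G_d(\lambda)=-\sum_{x\in\FF_{p^d}^\times}\langle\lambda,x\rangle_d\,\zeta^{\operatorname{Tr}(x)}.\]
We have $G_d(1)=1$ and $G_d(\lambda^p)=G_d(\lambda)$. The Hasse--Davenport relation gives $G_{dm}(\lambda)=G_d(\lambda)^m$. If $\lambda\ne1$, every conjugate of $G_d(\lambda)$ has absolute value $p^{d/2}$, and $G_d(\lambda)\equiv-\sum_x\langle\lambda,x\rangle_d=0$ modulo $1-\zeta$.

Define $\theta(g)=\prod G_d(\lambda)$. The product runs over the irreducible factors of the characteristic polynomial of $g$, with multiplicity, where $d$ is the degree of the factor and $\lambda$ is one of its roots. Then (i) and (ii) hold.

It remains to compute the coefficients of $\theta$. On a maximal torus $T=\prod_{i=1}^c\FF_{p^{d_i}}^\times$ we have $\theta(t)=\prod_iG_{d_i}(t_i)$, by Hasse--Davenport. For $s\in T$, let $\hat s\in\Irr(T)$ be given by the pairings. Since $\theta(g)$ depends only on the semisimple part of $g$, \cite[Proposition 7.11]{DL} gives
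\[\langle\theta,R_T(\hat s)\rangle=\langle\theta|_T,\hat s\rangle=(-1)^c\,\zeta^{\operatorname{tr}(s)}.\]
By \cite{Gre,LS}, every irreducible character of $\GL(V)$ has the form
\[\chi=\pm\frac1{|W_s|}\sum_{w\in W_s}\varphi(w)R_{T_w}(\hat s).\]
Here $s$ is semisimple, $W_s$ is the product of symmetric groups given by the multiplicities of its eigenvalues, and $\varphi\in\Irr(W_s)$. The torus $T_w$ contains $s$ and has one factor for each cycle of $w$. Thus $(-1)^c$ is the sign of $w$, up to a sign independent of $w$. It follows that $\langle\theta,\chi\rangle$ is $0$ or $\pm\zeta^{\operatorname{tr}(s)}$.
\end{proof}

\begin{pro}\label{pro:bessel}
Let $V$ be an $\FF_pH$-module on which no non-trivial $p$-regular element of $H$ acts trivially, and let $M\le H$. Then
\[z(M)\le\frac1{|M|}\sum_{h\in M^0}\delta(h)\qquad\text{and}\qquad k(M)\le\sum_{\eta\in\Irr(B_0(H))}\frac1{|M|}\sum_{h\in M}|\eta(h)|^2\delta(h).\]
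\end{pro}

\begin{proof}
Pull $\theta$ back to $M$, and let $\theta^0$ agree with $\theta$ on $M^0$ and vanish elsewhere. Let $\chi\in\Irr(M)$, with central character $\omega_\chi$. Summing over the $p$-regular classes $K$ of $M$, we get
\[\frac{|M|}{\chi(1)}\langle\theta^0,\chi\rangle=\sum_K\theta(x_K)\,\overline{\omega_\chi(\widehat K)}\equiv1\pmod{1-\zeta}.\]
Hence $\langle\theta^0,\chi\rangle\neq0$ for every $\chi$.

By the inequality of the arithmetic and geometric means, the average of $|a^\sigma|^2$ over the conjugates of a non-zero algebraic integer $a$ is at least $1$. If $\chi$ has defect zero, then $\langle\theta^0,\chi\rangle=\langle\theta,\chi\rangle$ is such an integer. Apply Bessel's inequality to each Galois conjugate of $\theta^0$ and take the average. By Proposition \ref{pro:theta}(ii), this gives the first bound.

The characteristic function of $H^0$ is a linear combination of the characters $\eta\in\Irr(B_0(H))$. So for each $\chi\in\Irr(M)$, one of the algebraic integers $\langle\theta\eta|_M,\chi\rangle$ is non-zero. The set $\Irr(B_0(H))$ is Galois stable, and the same averaging gives the second bound.
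\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The group $H=G/V$ acts faithfully on $V/\Phi(V)$, and $k(G)\le|\Phi(V)|\,k(G/\Phi(V))$. We may therefore assume that $V$ is elementary abelian. An element $h\in H$ fixes $|\C_V(h)|$ characters of $V$, and $\delta(h)|\C_V(h)|\le|V|$. Applying Proposition \ref{pro:bessel} to the stabilisers $H_\lambda$ of the characters $\lambda\in\Irr(V)$, we obtain
\[k(G)\le\sum_{\lambda}\frac{k(H_\lambda)}{|H:H_\lambda|}\le\sum_\eta\frac1{|H|}\sum_{h\in H}|\eta(h)|^2\delta(h)|\C_V(h)|\le|V|\,k(B_0(H)).\qedhere\]
\end{proof}

\section{Consequences of the weight conjecture}\label{sec:weights}

Blocks are taken over a complete discrete valuation ring $\cO$ with algebraically closed residue field $\kappa$ of characteristic $p$ and with enough roots of unity. Fix a maximal Brauer pair $(D,e_D)$ of $B$. For $R\le D$ write $(R,e_R)$ for the subpair it contains, and let $\cF=\cF_B$ be the fusion system. We refer to \cite{AKO,Lin} for these notions.

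\begin{thm}[\cite{OAI}]\label{thm:awc}
For every block $B$ of a finite group, $l(B)$ equals the number of conjugacy classes of $B$-weights.
\end{thm}

Recall Brauer's formula $k(B)=\sum l(b_x)$, where the sum runs over the classes of subsections $(x,b_x)$. Together with Theorem \ref{thm:awc}, it shows that $k(B)$ is the number of conjugacy classes of \emph{triples} $(R,x,\psi)$. In a triple, $R\le D$ is $\cF$-centric, $x\in\Z(R)$, and $\psi$ is a character of defect zero of $\N_G(R,e_R,x)/R$ lying over $e_R$. In terms of the K\"ulshammer--Puig classes $\alpha_R\in H^2(\Out_\cF(R),\kappa^\times)$, this reads
\begin{equation}\label{eq:kF}
k(B)=\sum_{R}\ \sum_{x\in\Z(R)/\Out_\cF(R)}z\bigl(\kappa_{\alpha_R}\Out_\cF(R)_x\bigr).
\end{equation}
Here $R$ runs over the classes of centric subgroups, and $z$ counts projective simple modules (see \cite{KLLS}).

\begin{lem}\label{lem:normal}
If $Q$ is normal in $\cF$, then the block $e_Q$ of $\N_G(Q,e_Q)$ has defect group $D$ and has $k(B)$ irreducible characters.
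\end{lem}

\begin{proof}
This block has defect group $D$ and fusion system $\cF$. If $R\ge Q$ is centric, then $\N_G(R,e_R)\le\N_G(Q,e_Q)$, so the two blocks have the same class $\alpha_R$. For an arbitrary centric $R$, the stabiliser of $R$ in $\Aut_\cF(RQ)$ maps onto $\Aut_\cF(R)$, and the kernel is a $p$-group. By the compatibility of the K\"ulshammer--Puig classes \cite[Theorem 8.14.5]{Lin}, the class $\alpha_{RQ}$ therefore determines $\alpha_R$. Now use \eqref{eq:kF}.
\end{proof}

\begin{lem}\label{lem:cover}
If $B$ covers a $G$-stable block $b$ of $N\unlhd G$, then $\bO_p(\cF_b)$ is normal in $\cF_B$, for a suitable choice of Brauer pairs.
\end{lem}

\begin{proof}
Put $T=D\cap N$, and choose a maximal $b$-pair $(T,f_T)$ with $e_Tf_T\ne0$. If $R\unlhd R'\le T$, then $\Br_{R'}(e_Rf_R)e_{R'}f_{R'}=e_{R'}f_{R'}$. Hence $e_R$ covers $f_R$ for every $R\le T$.

Let $Q_i$ be a term of the upper central series of $Q=\bO_p(\cF_b)$. It is strongly $\cF_b$-closed and is normalised by $\N_G(T,f_T)$. Suppose that $g\in G$ induces a morphism of $\cF_B$ on $\langle x\rangle$, where $x\in Q_i$. After multiplying $g$ by an element of $\C_G(x^g)$, we may assume that it maps $f_{\langle x\rangle}$ to $f_{\langle x^g\rangle}$. Since $G=\N_G(T,f_T)N$, it follows that $x^g\in Q_i$. So $Q$ has a central series of strongly $\cF_B$-closed subgroups, and it is normal by \cite[Proposition I.4.6]{AKO}.
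\end{proof}

The next result is an analogue for blocks of the inequality $k(G)\le k(N)k(G/N)$. It does not need a normal subgroup.

\begin{pro}\label{pro:product}
Suppose that $D=D_1\times D_2$ with $D_1,D_2\ne1$. Suppose also that every morphism of $\cF$ between centric subgroups either preserves or interchanges their intersections with $D_1$ and $D_2$. Put $c=1$ if no interchange occurs, and $c=2$ otherwise. Then
\[k(B)\le c\,k(B_1)\,k(B_2),\]
where $B_i$ is a block with defect group isomorphic to $D_i$. More precisely, $B_1$ is the block of $\C_G(D_2)/\Z(D_2)$ dominated by $e_{D_2}$, and $B_2$ is a block of $\N_G(R_1,e_{R_1},x_1)/R_1$ for some $R_1\le D_1$ and $x_1\in\Z(R_1)$.
\end{pro}

\begin{proof}
Redefine triples and their conjugacy by using only those elements of $G$ that preserve the factors. This replaces each normaliser by a subgroup of index at most $c$, so $k(B)$ is at most $c$ times the number of new classes.

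Let $(R,x,\psi)$ be a new triple. Write $x=x_1x_2$ with $x_i\in D_i$. Both $x_i$ centralise $R$, so they lie in $\Z(R)$. Put
\[R_1=R\cap D_1\ne1,\qquad X=\N_G(R_1,e_{R_1},x_1),\qquad \bar X=X/R_1.\]
An element of $X$ that normalises $(R,e_R)$ preserves the factors. If it fixes $x_2$ modulo $R_1$, it therefore fixes $x_2$. So the group on which $\psi$ is defined is the stabiliser of $e_R$ in $\N_{\bar X}(\bar R,\bar x)/\bar R$. By the Fong--Reynolds correspondence, $(R,x,\psi)$ determines a triple of a block $\beta$ of $\bar X$, and it can be recovered from that triple. Hence the number of new classes is at most $\sum k(\beta)$, summed over the classes of those $(R_1,x_1,\beta)$ that occur.

Let $S/R_1$ be a defect group of $\beta$, taken from a maximal Brauer pair above the pair of this triple. Lift it to a $B$-pair, and conjugate so that $S\le D$ and $R_1\le D_1$. The subgroup $\bar R$ is self-centralising, so it contains $\Z(S/R_1)$. It meets the normal subgroup $(S\cap D_1)/R_1$ trivially, and therefore $S\cap D_1=R_1$. Moreover $S$ contains a defect group of the block $e_{R_1}$ of $\C_G(R_1)$. Such a group has order at least $|\Z(R_1)||D_2|$, and is conjugate to one containing $D_2$. Thus $S=R_1\times D_2$.

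It remains to count the classes of $(R_1,x_1,\beta)$. By Brauer's first main theorem, $\beta$ is determined by the canonical character of a maximal Brauer pair. As above, this character corresponds to a character of defect zero of $\C_X(D_2)_{e_S}/R_1\Z(D_2)$. So it yields a triple of the block $e_{D_2}$ of $\C_G(D_2)$, whose second entry is $x_1\in D_1$. The group $\Z(D_2)$ acts freely on the classes of triples of $e_{D_2}$ by multiplying the second entry, and those with second entry in $D_1$ form a transversal. Their number is $k(e_{D_2})/|\Z(D_2)|\le k(B_1)$. Take for $B_2$ a block $\beta$ with $k(\beta)$ maximal.
\end{proof}

\begin{cor}\label{cor:product}
Let $L_1,\dots,L_n,N_0$ be pairwise commuting normal subgroups of $G$ whose product has $p'$-index. Assume that each $L_i$ is quasi-simple with centre of $p'$-order. Suppose that $B$ covers a block $b_i$ of positive defect of each $L_i$, and a block of defect zero of $N_0$. Then $k(B)\le|D|\prod_i\gamma(b_i)$.
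\end{cor}

\begin{proof}
We may assume that the covered blocks are $G$-stable. If $n=1$, Fong's reduction with respect to $N_0$ replaces $B$ by one of the blocks in the definition of $\gamma(b_1)$. If $n>1$, apply Proposition \ref{pro:product} with $D_1=D\cap L_1$ and $D_2=D\cap L'$, where $L'=L_2\cdots L_n$. Here $c=1$. The block $B_1$ satisfies our hypotheses for $L_1$ and $N_0\C_{L'}(D_2)/\Z(D_2)$. The block $B_2$ satisfies them for $L_2,\dots,L_n$ and $N_0(X\cap L_1)/R_1$, with $X$ as in the last proof. Conclude by induction on $n$.
\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{sec:red}

By \cite{GM}, a subgroup $T$ of the symmetric group of degree $n\ge4$ satisfies
\begin{equation}\label{eq:GM}
k(T)\le5^{(n-1)/3}.
\end{equation}
For $n\le3$ we have $k(T)\le n$. Thus $k(T)\le5^{n/3}$ for all $n$. We also need a standard fact.

\begin{lem}\label{lem:central}
Let $Z$ be a central $p$-subgroup of $H$, let $b$ be a block of $H$, and let $\bar b$ be the block of $H/Z$ dominated by $b$. Then $|\Irr(b\mid\lambda)|\le k(\bar b)$ for all $\lambda\in\Irr(Z)$.
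\end{lem}

\begin{proof}
The columns of the generalised decomposition matrix of $b$ form a basis of the functions on $\Irr(b)$. For $u\in Z$, multiplication by the function $\chi\mapsto\chi(u)/\chi(1)$ permutes this basis. Its trace $t(u)$ is therefore non-negative, and
\[|\Irr(b\mid\lambda)|=\frac1{|Z|}\sum_{u\in Z}\overline{\lambda(u)}\,t(u)\le\frac1{|Z|}\sum_{u\in Z}t(u)=k(\bar b).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Among the counterexamples with $|D|$ minimal, choose one with $|G:Z_0|$ minimal, where $Z_0=\bO_{p'}(\Z(G))$.

\smallskip
\emph{Step 1: first reductions.} By the Fong--Reynolds correspondence, $B$ covers a unique block $b_N$ of each $N\unlhd G$. Suppose that $Z_0\le N$ and that $b_N$ is nilpotent. By \cite{KP} (see \cite[Proposition 2.2]{EKKS}), $B$ is Morita equivalent to a block with the same defect group of a central $p'$-extension of a group of order $|G:N||D\cap N|$. By minimality, $N/Z_0$ is a $p$-group. In particular $\bO_{p'}(G)=Z_0$.

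Let $L_1,\dots,L_n$ be the components of $G$, let $E$ be their product, and let $b_i$ be the block of $L_i$ covered by $b_E$. By the previous paragraph, no $b_i$ has central defect groups.

By Lemma \ref{lem:normal} and minimality, $\bO_p(\cF_B)$ is normal in $G$. Apply Lemma \ref{lem:cover} to $L_i\unlhd E$ and to $E\unlhd G$. We find that $\bO_p(\cF_{b_i})\le\bO_p(G)\cap L_i\le\Z(L_i)$. So the block $\bar b_i$ of $L_i/\Z(L_i)_p$ has positive defect, and $\bO_p(\cF_{\bar b_i})=1$. We assume that $\gamma(\bar b_i)\le5^{-1/3}$ for all $i$, and derive a contradiction.

\smallskip
\emph{Step 2: the order of $D$.} Let $G_0$ be the kernel of the action of $G$ on its components. Put $Q=\bO_p(G)$, $Z=Q\cap E$ and $C=\C_{G_0}(Q)$. The generalised Fitting subgroup $Z_0QE$ is self-centralising and the groups $\Out(L_i)$ are solvable, so $C/E$ is solvable. Define normal subgroups $R$ and $P$ of $G$ by
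\[R/E=\bO_{p'}(C/E),\qquad P/R=\bO_p(C/R).\]
Then $P/R$ is self-centralising in $C/R$.

The group $D_1=D\cap PQ$ is a defect group of $b_{PQ}$, and $D_1R=PQ$. An element centralising $D_1$ centralises $Q$. It also normalises each $L_i$, because $D\cap L_i$ is not central. So it lies in $C$ and centralises $P/R$, and hence it lies in $P$. By \cite[Theorem 15.1]{Alp86}, $B$ is the only block covering $b_{PQ}$, and so the only one covering $b_R$. Therefore
\[|D|=|D\cap E|\,|G:R|_p.\]

\emph{Step 3: counting characters.} The group $Z$ is central in $R$, and $R/Z$ is a $p'$-extension of $E/Z$ that normalises each component. By Lemma \ref{lem:central} and Corollary \ref{cor:product}, the fibres of the $G$-map $\Irr(b_R)\to\Irr(Z)$ have size at most $m=5^{-n/3}|(D\cap E)/Z|$. Put $\Gamma=Z\rtimes G_0/R$. Then
\[k(B)\le k(G/R,\Irr(b_R))\le m\,k(Z\rtimes G/R)\le m\,k(G/G_0)\,k(\Gamma)\le|(D\cap E)/Z|\,k(\Gamma).\]

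The subgroup $Z\times PQ/R$ is a normal $p$-subgroup of $\Gamma$. Consider a $p'$-element of $\Gamma$ that centralises it, and lift its image in $G_0/R$ to a $p'$-element $g\in G_0$. Then $g$ centralises $Z$ and $Q/Z\cong QR/R$, so it centralises $Q$ and lies in $C$. It also centralises $P/R$, so $g\in R$. Hence $\bO_p(\Gamma)$ is self-centralising.

If $\Gamma\ne1$, the principal block of $\Gamma/\bO_p(\Gamma)$ has smaller defect than $B$. So Theorem \ref{thmB} and the minimality of $|D|$ give $k(\Gamma)\le|\Gamma|_p\le|Z||G:R|_p$. Thus $k(B)\le|D|$, a contradiction.
\end{proof}

\section{Defect groups with an abelian maximal subgroup}\label{sec:abelian}

From now on $p=3$. For a centric subgroup $R$ and $H\le\Out_\cF(R)$, put
\[z_R(H)=\sum_{\mu\in\Irr(R)/H}z(\kappa_{\alpha_R}H_\mu).\]
By \cite{Rob04} and \cite[Theorems 1.1 and 1.2]{KLLS}, Theorem \ref{thm:awc} implies that
\begin{equation}\label{eq:owc}
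k(B)=\sum_Rw_R,
\end{equation}
where $R$ runs over the classes of centric radical subgroups. The term $w_R$ is the alternating sum of the numbers $z_R(H_\sigma)$ over the classes of normal chains $\sigma$ of $3$-subgroups of $H=\Out_\cF(R)$. In particular $w_D=z_D(\Out_\cF(D))$. If $H$ has a Sylow $3$-subgroup $P$ of order $3$, then $w_R=z_R(H)-z_R(\N_H(P))$.

\begin{pro}\label{pro:local}
Suppose that $D$ is non-abelian and has an abelian subgroup $A$ of index $3$.
\begin{enumerate}
\item If $|D'|\ge9$, then $k(B)\le\frac49|D|$.
\item If $|D'|=3$ and $\bO_3(\cF)=1$, then $|D|=27$.
\item If $|D|=27$ and $D$ is not normal in $\cF$, then $k(B)\le14$.
\end{enumerate}
\end{pro}

\begin{proof}
Put $Z=\Z(D)$. For $x\in D\setminus A$, the map $a\mapsto[a,x]$ induces an isomorphism $A/Z\cong D'$. Let $Z_2/Z$ be the subgroup corresponding to $Z\cap D'$. If $|D'|\ge9$, then $A$ is the only abelian maximal subgroup of $D$.

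\smallskip
\emph{Step 1: radical subgroups.} Let $R\ne D$ be centric, radical and fully normalised, with $R\ne A$ if $|D'|\ge9$. Put $H=\Out_\cF(R)$, $P=\Out_D(R)$ and $K=\bO^{3'}(H)$. We claim that $K\cong\SL_2(3)$.

If $|D'|=3$, then $R$ is abelian and $|R:Z|=3$. If $|D'|\ge9$, write $R=R_0\langle x\rangle$ with $Z\le R_0=R\cap A$. The group $\N_A(R)$ is larger than $R_0$, and it centralises both $R_0$ and $R/R_0$. As $R$ is radical, $R_0$ is not $\Aut_\cF(R)$-invariant. So either $R=Z\langle x\rangle$ is abelian, or $R$ is non-abelian with centre $Z$ of index $9$.

Suppose that $R$ is abelian. Then $P$ consists of all elements of $H$ that centralise $Z$ and $R/Z$, and $\C_R(u)=Z$ for $1\ne u\in P$. So distinct Sylow $3$-subgroups $P$ and $P^h$ of $H$ meet trivially. The group they generate acts faithfully on $R/(Z\cap Z^h)$, which has order $9$. Hence this group is $\SL_2(3)$, and $|P|=3$. Its central involution $\tau$ normalises $P$, inverts $[R,P]$ and centralises $Z/[R,P]$. Since $\N_H(P)$ acts on $Z$ through a $3'$-group, the action of $\tau$ on $Z$ does not depend on $h$. Thus $Z_R:=\C_Z(\tau)=Z\cap Z^h$ is centralised by $K$. It follows that $K\cong\SL_2(3)$ and $R=V\times Z_R$, with $V$ the natural module.

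Suppose that $R$ is non-abelian. Then $K$ centralises $Z$ and acts faithfully on $R/Z$, so again $K\cong\SL_2(3)$. The group $Z_2$ centralises $Z$ and $R/Z$. Since $R$ is radical and centric, we get $R_0=Z_2$.

When $|D'|\ge9$, both cases give $|Z\cap D'|=|Z_2:Z|=3$, and so $|A:ZD'|=3$. Hence the subgroups $Z\langle x\rangle$ fall into three $D$-classes. If $Z_2\langle x\rangle$ is $\cF$-conjugate to a centric radical subgroup, then $Z\langle x\rangle$ is $\cF$-conjugate to $Z_2$ and is not centric. So there are at most three classes of subgroups $R$.

\smallskip
\emph{Step 2: we have $w_R\le z_R(H)\le|Z|$.} If $\mu\in\Irr(R)$ is not $K$-invariant, then $K_\mu$ is a normal subgroup of order $3$ of $H_\mu$, and $\mu$ contributes nothing. The group $K$ has trivial multiplier and a single character of defect zero. So a $K$-invariant $\mu$ contributes at most $k(H_\mu/K)$.

If $R$ is non-abelian, the $K$-invariant characters correspond to $\Irr(Z)$, and the $3'$-group $H/K$ acts faithfully on $Z$. If $R$ is abelian, they correspond to $\Irr(Z_R)$. In this case $H/K$ acts faithfully on $Z_R\times\bigwedge^2V$, a group of order $|Z|$. Either way, Theorem \ref{thmB} gives $z_R(H)\le|Z|$.

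\smallskip
\emph{Step 3: proof of (i).} Put $W=\Aut_\cF(A)$, and let $P_A\cong D/A$ be its Sylow $3$-subgroup. Apply \eqref{eq:owc} to the block $e_A$ of $\N_G(A,e_A)$. This shows that $w_D+w_A$ is the number of characters of that block, which is at most $k(W,\Irr(A))$.

A group $M$ with Sylow $3$-subgroup $P_A$ satisfies $k(M)=z(M)+k(\N_M(P_A))$, by Brauer's theory of blocks of defect one. Therefore
\[k(W,\Irr(A))=\sum_{\lambda\in\Irr(A)/W}z(W_\lambda)+k\bigl((A/D')\rtimes\N_W(P_A)\bigr).\]
The group $\N_W(P_A)/P_A$ acts faithfully on $(A/D')\times P_A$. So the last term is at most $|D:D'|\le|D|/9$, by Theorem \ref{thmB}. For the sum, apply the first bound of Proposition \ref{pro:bessel} to the direct sum of the $W$-chief factors of $A$. Since $\delta(h)|\C_A(h)|=|A|$ for $h\in W^0$, the sum is at most $|A||W^0|/|W|$. If no subgroup $R$ as in Step 1 exists, we get $k(B)\le|D|/3+|D|/9$, as required.

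Suppose that $R$ exists. By saturation, the central involution of $K$ comes from an $\cF$-automorphism of $\N_D(R)$. By Step 1, no $\cF$-conjugate of the non-abelian group $\N_D(R)$ lies in a proper centric radical subgroup. So this automorphism extends to $D$, by Alperin's fusion theorem. It inverts $R/Z$, and hence $D/A$. Thus $P_A$ is inverted in $W$, which gives $|W^0|=\frac23|W|$. Since $|Z|=|D|/(3|D'|)\le|D|/27$, we obtain
\[k(B)\le\tfrac29|D|+\tfrac19|D|+3|Z|\le\tfrac49|D|.\]

\emph{Step 4: proof of (ii) and (iii).} Here $D$ is not normal in $\cF$, so some $R$ exists. For each $R$, the involution $\tau$ extends to $D$. It inverts $D'$ and centralises $Z/D'$. As $\Aut_\cF(D)$ acts on $Z$ through a $3'$-group, the subgroup $Z_R=\C_Z(\tau)$ does not depend on $R$. It is then invariant under the automiser of every centric radical subgroup, and so it is normal in $\cF$. If $\bO_3(\cF)=1$, this forces $|R|=9$, which proves (ii).

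Finally let $|D|=27$. Then $H$ is $\SL_2(3)$ or $\GL_2(3)$, and both have trivial multiplier. We find $z_R(H)=z_R(\N_H(P))=|H:K|$, so $w_R=0$ and $k(B)=w_D$. The linear characters of $D$ contribute at most $9$ to $w_D$, by Theorem \ref{thmB}. The two non-linear characters are interchanged by $\tau$. Their stabiliser in $\Out_\cF(D)$ is a subgroup of $Q_8$, so they contribute at most $5$.
\end{proof}

\begin{cor}\label{cor:local}
Let $b$ be a block of a quasi-simple group $L$ with centre of $3'$-order. Assume that $D_b\ne1$, that $\bO_3(\cF_b)=1$, and that $D_b$ has an abelian subgroup of index at most $3$. Then $\gamma(b)\le14/27$.
\end{cor}

\begin{proof}
The group $D_b$ is not abelian. By (i) and (ii) we may assume that $|D_b|=27$, and that $\Aut_{\cF_b}(R)\ge\SL_2(3)$ for some $R$ of order $9$. Let $\tilde b$ be a block covering $b$ of a $3'$-extension $X$ of $L$. The group $\N_L(R,e_R)$ centralises the $3'$-group $\C_X(R)/\C_L(R)$. It therefore permutes the blocks of $\C_X(R)$ covering $e_R$ through an abelian $3'$-group of linear characters. So $\SL_2(3)$ is also induced on $R$ in the fusion system of $\tilde b$, and (iii) applies to $\tilde b$.
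\end{proof}

\section{Quasi-simple groups}\label{sec:qs}

Throughout this section, $L$ is quasi-simple with centre of $3'$-order, and $S=L/\Z(L)$. We let $b$ be a block of $L$ with defect group $D\ne1$ and with $\bO_3(\cF_b)=1$. Our goal is the following.

\begin{thm}\label{thm:qs}
Assume that Conjecture \ref{conj} holds for all $3$-blocks with defect groups of order less than $|D|$. Then $\gamma(b)\le0.54$.
\end{thm}

By Corollary \ref{cor:local} we may assume that $D$ has no abelian maximal subgroup, so that $|D|\ge3^5$. Let $\tilde b$ be a block covering $b$ of a $3'$-extension $X$ of $L$. We may assume that $b$ is $X$-stable.

\subsection{Automorphisms and two generating functions}

Let $X[b]$ be the group of elements of $X$ that induce inner automorphisms of the algebra $\cO Lb$, and put $\iota=|X:X[b]|$. The blocks of $X[b]$ covering $b$ are Morita equivalent to $b$ \cite{Dad73,Kul}. Hence
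\begin{equation}\label{eq:iota}
k(\tilde b)\le\iota\,k(b),\qquad\iota\le|\Out(S)|_{3'}.
\end{equation}
If $b$ is principal, every element that centralises $D$ lies in $X[b]$ \cite{Alp76,Dad77}.

For other blocks we use a form of Dade's criterion \cite{Dad73}. Let $A$ be a characteristic abelian subgroup of $D$ with $\C_D(A)=A$, and let $\xi$ be the canonical character of $e_A$. Let $W\unlhd\widehat W$ be the groups induced on $A$ by $\N_L(A,e_A)$ and $\N_X(A,e_A)$. Take $y\in\C_X(A)$ fixing $e_A$. An element $n\in\N_L(A,e_A)$ multiplies an extension of $\xi$ to $\C_L(A)\langle y\rangle$ by a linear character, whose value at $y$ we call $\mu_y(n)$. Then $y\mapsto\mu_y$ is a homomorphism onto a group $Y$ of linear characters of $W$. It is trivial on $\C_L(A)\C_X(L)$.

\begin{lem}\label{lem:iota}
We have $\iota\le|\widehat W:W||Y|$.
\end{lem}

\begin{proof}
Since $X=L\N_X(A,e_A)$, it suffices to show that $\mu_y=1$ implies $y\in X[b]$. Put $m=|L\langle y\rangle:L|$ and $N=\N_L(A,e_A)$. If $\mu_y=1$, the $m$ extensions of $\xi$ are $N$-invariant, so they give $m$ blocks of $N\langle y\rangle$ covering $e_A$. As $N\ge\N_L(D,e_D)$, the Harris--Kn\"orr theorem \cite{HK} gives $m$ blocks of $L\langle y\rangle$ covering $b$. These are permuted regularly by the linear characters of $L\langle y\rangle/L$. So each of them is isomorphic to $b$ by multiplication with its idempotent, and $y$ is inner on $b$.
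\end{proof}

Let $\Pi(x)=\prod_{i\ge1}(1-x^i)^{-1}$, and let $Q\ge3$ be a power of $3$. Define $K$ and $K'$ by
\begin{align*}
\sum_wK(w)x^w&=\Pi(x)^{(Q+3)/2}\prod_{j\ge1}\Pi(x^{3^j})^{Q/3},\\
\sum_mK'(m)x^m&=\Pi(x)^{Q}\prod_{j\ge1}\Pi(x^{3^j})^{2Q/3}.
\end{align*}
The $n$-th coefficient of either series is a polynomial in $Q$ of degree at most $n$ with non-negative coefficients. So $K(n)/Q^n$ and $K'(n)/Q^n$ are largest for $Q=3$, where the values are as follows.
\[\begin{array}{c|cccccccc}
n&1&2&3&4&5&6&7&8\\\hline
K(n)&3&9&23&54&117&245&486&936\\
K'(n)&3&9&24&57&126&270&546&1071
\end{array}\]
For $Q=3$ and $x=1/2$, the two series are less than $49$ and $57$ respectively. Using the table for $w\le8$, we conclude that
\begin{equation}\label{eq:K}
K(w)\le\tfrac3{80}\,Q^w|w!|_3\quad(w\ge6),\qquad K'(m)\le57\,(2Q/3)^m.
\end{equation}

\subsection{Alternating groups, sporadic groups and defining characteristic}

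\begin{pro}\label{pro:easy}
Assume that $S$ is alternating, sporadic, or of Lie type in characteristic $3$, or that $L$ is an exceptional cover. Then $\gamma(b)\le14/27$.
\end{pro}

\begin{proof}
If $S$ is alternating, $b$ has weight $w\ge6$ and $|D|=3^w|w!|_3$. A block of weight $w$ of a symmetric group, or of its double cover, has at most $K(w)$ characters, with $Q=3$ (see \cite{Ols}). So \eqref{eq:iota} and \eqref{eq:K} give $k(\tilde b)\le4K(w)\le\frac3{20}|D|$.

In the other cases we use $k(b)\le k(S)$. We show that $b$ has maximal defect and that
\begin{equation}\label{eq:crude}
k(S)\,|\Out(S)|_{3'}\le\tfrac{14}{27}|S|_3.
\end{equation}
The exceptional covers whose Sylow $3$-subgroups have no abelian maximal subgroup are those of $\PSU_6(2)$, $\ty F_4(2)$ and ${}^2\ty E_6(2)$. For these and for the sporadic groups, the known character tables \cite{Atlas} show that a $3$-block of defect at least $5$ has maximal defect, and that \eqref{eq:crude} then holds.

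Let $S$ be of Lie type over $\FF_q$ with $q=3^f$, of rank $\rho$ and with $N$ positive roots. Blocks of positive defect have maximal defect. The groups $\PSL_2(q)$, $\PSU_3(q)$ and ${}^2\ty G_2(q)$ do not occur, since their Sylow $3$-subgroups are normal in the fusion system. For $\PSL_3(q)$ and $\mathrm{PSp}_4(q)$ we have $q\ge9$ and $|\Out(S)|=2f$. The class number is at most $q^2+q$ and $q^2+5q+10$ respectively, so \eqref{eq:crude} holds.

In general $k(S)\le27.2\,q^\rho$ by \cite[Theorem 1.1]{FG}, so it suffices that $53|\Out(S)|_{3'}\le q^{N-\rho}$. Among the remaining groups, this fails only for $\ty G_2(3)$, $\PSL_4(3)$, $\PSU_4(3)$ and $\PSL_4(9)$. The first three have $23$, $29$ and $20$ classes. For the last one, $k(\SL_4(q))\le2.5\,q^3$ by \cite{FG}. So all four satisfy \eqref{eq:crude}.
\end{proof}

\subsection{Basic blocks of groups of Lie type}

We may now assume that $L=\bG^F/Z$. Here $\bG$ is simple and simply connected in characteristic different from $3$, and $Z$ is a central subgroup containing $\Z(\bG^F)_3$. The Suzuki and Ree groups and the groups of types $\ty B_2$, $\ty G_2$, $\ty D_4$ and ${}^3\ty D_4$ are excluded by our assumption on $D$. So $F$ is a Frobenius map over a field $\FF_q$. Put $Q=(q^2-1)_3$.

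The block $b$ lies in a series $\cE_3(\bG^F,s)$, where $s$ is a semisimple $3'$-element of the dual group \cite{BM}. We call $b$ \emph{basic} if $s$ is isolated, or if $\bG$ has type $\ty D_n$ and $s$ is the image of an element of $\mathrm{SO}_{2n}$ with eigenvalues $\pm1$. The next two propositions are proved under the hypothesis of Theorem \ref{thm:qs}.

\begin{pro}\label{pro:classical}
If $b$ is basic and $\bG$ is of classical type, then $\gamma(b)\le14/27$.
\end{pro}

\begin{proof}
\emph{Case 1: $\bG^F=\SL_m^\eps(q)$ with $3\mid q-\eps$.} Then $b$ is the principal block and $m\ge6$. An automorphism of $3'$-order that normalises the diagonal torus acts on its Sylow $3$-subgroup as a permutation times $\pm1$. Hence $\iota\le2$.

The principal block of $\GL_m^\eps(q)$ has $K'(m)$ characters \cite{FS82}. Of these, $K'(m/3)$ are fixed by a linear character of order $3$, where we read $K'(m/3)=0$ if $3\nmid m$. Put $u=|\Z(\bG^F)|_3$, so that $u\le\min(m,Q)$ and $|D|=Q^{m-1}|m!|_3/u$. Clifford theory gives
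\begin{equation}\label{eq:SL}
\frac{k(b)}{|D|}\le\frac{u\bigl(K'(m)+(u^2-1)K'(m/3)\bigr)}{Q^m\,|m!|_3}.
\end{equation}
For $m=6$ the right-hand side is at most $114/729$. For $m=7,8$ it is less than $0.03$. For $m\ge9$ it is less than $0.18$, by \eqref{eq:K}. Hence $\gamma(b)<0.36$.

\smallskip
\emph{Case 2: all other groups.} We recall the structure of $b$ from \cite{FS82,FS89,CE94,CE99,Eng08}. The block has weights $w_1\ge w_2\ge0$, attached to the $F$-orbits on the eigenvalues $\pm1$ of $s$. We put $w_2=0$ if there is only one orbit, as happens in type $\ty A$. The following hold.
\begin{itemize}
\item[(a)] We have $D=D_1\times D_2$ with $D_i=C_Q\wr P_i$, where $P_i$ is a Sylow $3$-subgroup of the symmetric group of degree $w_i$. Let $A$ be the product of the base groups. Then $W=\Aut_{\cF_b}(A)$ acts by signed permutations, and has $W_0=W(\ty D_{w_1})\times W(\ty D_{w_2})$ as a normal subgroup.
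\item[(b)] A Brauer pair $(R,e_R)$ records the element $s$ \cite{BM}. It therefore splits the subspace of the natural module moved by $R$ into two parts, one for each eigenvalue, up to interchange. So if $w_2>0$, both $b$ and $\tilde b$ satisfy the hypothesis of Proposition \ref{pro:product}, with $c=1$ unless $w_1=w_2$.
\item[(c)] The associated unipotent block of weight $w_i$ of a general linear, unitary, symplectic or full orthogonal group has $K(w_i)$ characters (see also \cite{Mal18}). The characters of $b$ arise from these by restricting to a subgroup of index at most $2$ in each factor, and by inducing to an overgroup of index $2$ if the factors are interchanged. Thus $k(b)\le2K(w_1)$ if $w_2=0$, and $k(b)\le8K(w_1)K(w_2)$ in general.
\end{itemize}
The group $A$ is the only abelian subgroup of its order in $D$, so Lemma \ref{lem:iota} applies. Our assumption on $D$ means that $w_1\ge6$ or $w_2\ge3$.

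If $w_2=0$, then $W\le\widehat W\le W(\ty B_{w_1})$, and Lemma \ref{lem:iota} gives $\iota\le4$. By \eqref{eq:K}, $\gamma(b)\le8\cdot\frac3{80}$.

If $w_2\in\{1,2\}$, then $D_2$ is abelian and strongly closed. It is then normal in $\cF_b$, contrary to our hypothesis.

If $3\le w_2\le5$, apply Proposition \ref{pro:product} to $\tilde b$. By Proposition \ref{pro:local}(i), $k(B_2)\le\frac49|D_2|$. If $w_1>w_2$, then $c=1$ and $k(B_1)\le|D_1|$ by the hypothesis of Theorem \ref{thm:qs}, so $\gamma(b)\le4/9$. If $w_1=w_2$, then $\gamma(b)\le2(4/9)^2$.

If $w_2\ge6$, then $|\widehat W:W_0|\le8$ and $|W:W'|\le4|W:W_0|$. So $\iota\le32$, and $\gamma(b)\le256(3/80)^2=0.36$.
\end{proof}

\begin{pro}\label{pro:exceptional}
If $b$ is basic and $\bG$ is of exceptional type, then $\gamma(b)\le14/27$.
\end{pro}

\begin{proof}
Let $\eps=\pm1$ with $q\equiv\eps\pmod3$. The blocks in question are classified in \cite{Eng00} and \cite[Theorem 1.2]{KM}. Each defect group is an extension of an abelian group $A$ by a Sylow $3$-subgroup of a relative Weyl group $W$. By our assumption $9$ divides $|W|$. The tables of these papers then leave three cases:
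\begin{itemize}
\item[(1)] the principal blocks;
\item[(2)] the unipotent block of $\ty E_8(q)$ labelled by the cuspidal character $\ty D_4[1]$, where $W=W(\ty F_4)$ and $|D|=9Q^4$;
\item[(3)] the blocks of largest defect for the elements $s$ in the table below, where $A$ is the Sylow $3$-subgroup of a torus $T$ of order $(q-\eps)^\rho$, taken modulo $Z$, and $\rho$ is the rank.
\end{itemize}
In cases (2) and (3), $|A:\C_A(U)|>|U|$ for each non-trivial abelian $3$-subgroup $U$ of $W$. So $A$ is the only abelian subgroup of its order in $D$, and Lemma \ref{lem:iota} applies.

\smallskip
\emph{Case (1).} Field and graph automorphisms induce a group of order at most $2$ on $A$, modulo $W$ and $3$-elements. Hence $\iota\le2$.

For a $3$-element $t$ of the dual group, let $a(t)$ be the order of the group of $F$-fixed components of its centraliser. Count the pairs consisting of a maximal torus and one of its $3$-elements. This shows that $\sum_t1/a(t)$, summed over the classes of $3$-elements, is the average of $|T_w|_3$ over the Weyl group.

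Let $\bG^F$ be $\ty E_6^\eps(q)$, $\ty E_7(q)$ or $\ty E_8(q)$, with degrees $d_i$. If $T_w$ has $j$ factors $q-\eps$ in its order polynomial, then $|T_w|_3\le Q^j3^{(\rho-j)/2}\le Q^\rho\sqrt3^{\,j-\rho}$. By the Shephard--Todd formula, the average is at most
\[Q^\rho\prod_i\frac{\sqrt3+d_i-1}{\sqrt3\,d_i}.\]
The product is less than $0.082$ in all three cases. For $\ty E_7$ and $\ty E_8$ we have $a(t)=1$, and a Lusztig series $\cE(\bG^F,t)$ has at most $76$ and $166$ elements respectively. Here $|D|=81Q^7$ and $243Q^8$. So $|\cE_3(\bG^F,1)|<0.08|D|$.

For $\ty E_6^\eps(q)$, the characters trivial on the centre come from the elements $t$ in a subgroup of index $3$. This divides the average by $3$, and $|D|=81Q^6/3$. If $a(t)=3$, the connected centraliser of $t$ has at most $27$ unipotent characters. So $a(t)|\cE(\bG^F,t)|\le243$ for all $t$, and $k(b)\le0.246|D|$. Thus $\gamma(b)<1/2$ for these three groups.

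For $\ty F_4(q)$ we have $|D|=9Q^4$, and the number of classes of $3$-elements is
\[\nu=\frac{Q^4+24Q^3+318Q^2+936Q+513}{1152}\le6(Q/3)^4.\]
The group $\ty E_6^{-\eps}(q)$ contains $\ty F_4(q)$ with $3'$-index, so it has at most $\nu$ such classes. In both groups, $\cE(\bG^F,t)$ has at most $37$ elements for $t=1$, and at most $14$ otherwise. Hence
\begin{equation}\label{eq:F4}
k(b)\le37+14(\nu-1)\le\tfrac{107}{729}|D|,
\end{equation}
and $\gamma(b)<0.3$.

\smallskip
\emph{Case (2).} By \cite[Theorem B]{Eng00}, a character of $b$ in $\cE(\bG^F,t)$ corresponds to a unipotent character outside the principal block of the centraliser of $t$. This centraliser must then contain a Levi subgroup $\bL$ of type $\ty D_4$. So the class of $t$ corresponds to an $F$-stable orbit of $W(\ty F_4)$ on the $3$-elements of the torus $\Z(\bL)$, and there are $\nu$ such orbits. By \cite{Eng00}, $b$ contains fewer than $37$ unipotent characters. For $t\ne1$, at most $12$ unipotent characters of the centraliser lie outside its principal block. So \eqref{eq:F4} holds again.

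Field automorphisms act on $A$ as scalars times elements of $W$, and $-1\in W$. Thus $\widehat W=W$. The group $Y$ has exponent at most $2$, and it is cyclic because $\Out(S)$ is. So $\iota\le2$ and $\gamma(b)<0.3$.

\smallskip
\emph{Case (3).} Let $W^\circ\unlhd W$ be the Weyl group of the connected centraliser of $s$. The canonical character $\xi$ is the linear character of $T$ dual to $s$. Let $n$ represent a reflection of $W^\circ$ inside the corresponding root subgroup $\SL_2$. For $y$ centralising $A$, the commutator $[n,y]$ lies in the torus of that subgroup, on which $\xi$ is trivial. So $\mu_y$ is trivial on $W^\circ$, and Lemma \ref{lem:iota} gives $\iota\le|\widehat W:W^\circ|$. This is at most the index $j$ of $W^\circ$ in its normaliser in the automorphism group of the root system.

Let $a=a(s)$. By Jordan decomposition, $k(b)$ is at most $a$ times the product, over the simple factors $\mathbf H$ of the connected centraliser, of the numbers $|\cE_3(\mathbf H^F,1)|$. Here $\mathbf H$ is taken to be simply connected. These numbers are as follows.
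\begin{itemize}
\item For $\ty A_{m-1}$ with $3\nmid m$, the number is $K'(m)/Q$. For $\ty A_1$ it is at most $Q$.
\item For $\ty A_5$ it is bounded as in \eqref{eq:SL}, and for $\ty E_7$ as in case (1).
\item For $\ty D_n$ with $n\le8$ it is at most $2K(n)+K(n-4)$.
\end{itemize}
We obtain $\gamma(b)\le ajr$, with the following values.
\[\begin{array}{c|l|c|c|l}
\bG&\text{centraliser}&a&j&r\\\hline
\ty E_6&\ty A_5\ty A_1&1&2&114/729\\
\ty E_7&\ty A_7&2&2&357/3^9\\
\ty E_7&\ty D_6\ty A_1&1&1&499/3^8\\
\ty E_7&\ty A_3\ty A_3\ty A_1&2&4&(19/81)^2\\
\ty E_8&\ty D_8&1&1&1926/3^{10}\\
\ty E_8&\ty E_7\ty A_1&1&1&0.08\\
\ty E_8&\ty D_5\ty A_3&1&2&(237/729)(19/81)\\
\ty E_8&\ty A_7\ty A_1&1&2&357/3^9\\
\ty E_8&\ty A_4\ty A_4&1&4&(42/243)^2
\end{array}\]
In every row $ajr<0.45$.
\end{proof}

\subsection{Jordan decomposition and proof of Theorem \ref{thm:qs}}

We use the theorem of Bonnaf\'e, Dat and Rouquier \cite[Theorem 7.7]{BDR} in the form given in \cite{Ruh}. Let $\bL^*$ be an $F$-stable Levi subgroup of the dual group that contains $\C^\circ(s)$ and is normalised by $\C(s)^F$. Let $\bL$ be dual to $\bL^*$, and let $N$ be the stabiliser in $\bG^F$ of $\bL$ and of the idempotent $e_s^{\bL^F}$ of the series of $s$. Assume that $N/\bL^F$ is cyclic. The $(\bG^F,\bL^F)$-bimodule $M$, given by the middle cohomology of the Deligne--Lusztig variety cut by $e_s^{\bL^F}$, does not depend on the choice of a parabolic subgroup. It extends to $N$, and then induces a Morita equivalence between $\cO\bG^Fe_s^{\bG^F}$ and $\cO Ne_s^{\bL^F}$. Corresponding blocks have isomorphic defect groups and fusion systems.

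\begin{proof}[Proof of Theorem \ref{thm:qs}]
By Propositions \ref{pro:easy}, \ref{pro:classical} and \ref{pro:exceptional}, we may assume that $L=\bG^F/Z$ and that $b$ is not basic. If $\bG$ is not of type $\ty D$, let $\bL^*$ be the smallest Levi subgroup containing $\C^\circ(s)$. In type $\ty D$, lift $s$ to $\mathrm{SO}_{2n}$. Take for $\bL^*$ the Levi subgroup with an orthogonal factor on the sum of the eigenspaces for $\pm1$, and a linear factor on each other pair of dual eigenspaces. In all cases $N/\bL^F$ is a cyclic $3'$-group. Let $c$ be the block of $N$ corresponding to $b$.

\smallskip
\emph{Step 1: the factors of $\bL$.} Write $L_0=[\bL,\bL]^F=\prod_iH_i$, with one factor for each $F$-orbit of simple components. The block $c$ covers a block $c_i$ of $H_i$, which is basic by the choice of $\bL^*$ unless $H_i$ has Sylow $3$-subgroups with an abelian subgroup of index at most $3$.

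Since $\bO_3(\cF_b)=1$, we have $\bO_3(\cF_c)=Z_3$. Hence $\Z(\bL)^F_3=Z_3$. By Lemma \ref{lem:cover}, the fusion system of the image of $c_i$ modulo $Z$ has no non-trivial normal subgroup. If $H_i$ is not quasi-simple, its Sylow $3$-subgroups are abelian modulo the centre, so this image has defect zero. Let $L_1,\dots,L_r$ be the images modulo $Z$ of those $H_i$ for which the defect is positive, and let $b_i$ be their blocks. By Corollary \ref{cor:local} and Propositions \ref{pro:classical} and \ref{pro:exceptional}, we have $\gamma(b_i)\le14/27$.

We claim that the image of $L_0$ has $3'$-index in $\bar L=\bL^F/Z$. Indeed,
\[|\bL^F:L_0\Z(\bL)^F|=|\Z(L_0)|\big/\big|(\Z(\bL)/\Z^\circ(\bL))^F\big|,\]
so we may assume that $1\neq\Z(L_0)_3\le Z_3$. Then $\bG$ has type $\ty A$ or $\ty E_6$. Suppose that $\bG^F=\SL_n^\eps(q)$. Then $F$ permutes the diagonal blocks of $\bL$ transitively, and they have some size $m$. The denominator equals $\gcd(m,q-\eps)$, which is divisible by $|\Z(L_0)|_3$. In type $\ty E_6$, the inclusion $\Z(\bG)\le[\bL,\bL]$ forces $\Z(\bL)/\Z^\circ(\bL)\cong\Z(\bG)$, so both terms have $3$-part $3$. This proves the claim.

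\smallskip
\emph{Step 2: transferring $\tilde b$.} We show that $\tilde b$ is Morita equivalent to a block $b'$ of a group $X'$ in which $\bar L$ is normal of $3'$-index, and that $b'$ covers a block of $\bar L$ covered by $c$. From now on we work modulo $Z$.

The elements of $X$ act by bijective morphisms of $\bG$ that commute with $F$ and preserve the series of $s$. So $X=LX_1$, where $X_1$ is the stabiliser of $(\bL,e_s^{\bL^F})$. Since $M$ does not depend on the parabolic subgroup, it is $X_1$-stable as an $(L,\bar L)$-bimodule. Let $M'$ be an indecomposable summand of $bM$. Let $X_2\le X_1$ be the stabiliser of its isomorphism class, and put $N_2=N\cap X_2$.

The group $N/\bar L$ is cyclic of $3'$-order. By Clifford theory, $N$ is transitive on the summands of $bM$, so $X=LX_2$. Moreover $M'$ extends to $N_2$, uniquely up to linear characters of $N_2/\bar L$. The extension induces a Morita equivalence between $b$ and a Fong--Reynolds correspondent $c_2$ of $c$. Hence $\cO Xb$ is Morita equivalent to a crossed product of $\cO N_2c_2$ with $X/L$. In it, $g\in X_2$ acts by conjugation followed by a twist with a linear character of $N_2/\bar L$.

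The factor set of this crossed product takes values in $N_2\cdot\Z(\cO N_2c_2)^\times$. We have $\Z(\cO N_2c_2)^\times=\kappa^\times\times(1+J)$, where $J$ is the radical of this centre, and $1+J$ is uniquely divisible by the $3'$-number $|X:L|$. So we may choose the factor set in the product of $N_2$ and a finite group of $3'$-roots of unity. The homogeneous units then generate a finite group $X'$, and the crossed product is a sum of blocks of $X'$. Strictly speaking, $X'$ contains $\bar L$ modulo a normal $3'$-subgroup in the kernel of the block, which affects nothing below.

\smallskip
\emph{Step 3: conclusion.} We may assume that $X'$ stabilises the block of $\bar L$, and of the image of $L_0$, under $b'$. Then $X'$ permutes $L_1,\dots,L_r$, inducing a permutation group $T$. Apply Corollary \ref{cor:product} to the kernel of this action, with $N_0$ the product of the remaining factors. This gives
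\[k(\tilde b)=k(b')\le k(T)\,(14/27)^r\,|D|.\]
For $r\le3$ we have $k(T)(14/27)^r\le r(14/27)^r\le392/729<0.54$. For $r\ge4$, \eqref{eq:GM} gives $k(T)(14/27)^r<0.4$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:end}

Suppose that Conjecture \ref{conj} fails for some $3$-block, and choose a counterexample with $|D|$ minimal. Theorem \ref{thmC} provides a block $b$ of a quasi-simple group with $1<|D_b|\le|D|$, $\bO_3(\cF_b)=1$ and $\gamma(b)>5^{-1/3}>0.58$. By the minimality of $|D|$, the hypothesis of Theorem \ref{thm:qs} holds for $b$. Hence $\gamma(b)\le0.54$, a contradiction.\qed

\end{document}
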